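\documentclass{amsart}
\usepackage{amsmath,amssymb}
\renewcommand{\geq}{\geqslant}
\renewcommand{\leq}{\leqslant}
\newcommand{\Gs}{\Gamma_{\sup}}
\newcommand{\Hb}{\overline{H}}
\newcommand{\CC}{\mathcal{C}}
\newcommand{\DD}{\mathcal{D}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\title{Highest Stokes Waves with Arbitrary Vorticity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Periodic gravity waves on infinitely deep water are shown to attain Stokes' extreme form, with a stagnation point and a corner of $120^\circ$ at the crest, for every decaying vorticity function, whatever its sign and size, once the wavelength is large compared with the variation of the Bernoulli head. The extreme wave is a limit of a connected set of smooth waves which issues from a shear flow and which is allowed to overturn and to carry eddies. For any wavelength at which bifurcation occurs, either such a corner forms, possibly after the profile has crossed itself, or the wave speed approaches an explicit critical value. For certain vorticities the extreme wave necessarily overhangs. The proofs combine degree theory with a hodograph identity in which the vorticity does not appear.
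\end{abstract}

\maketitle

\section{Introduction}

Consider a two-dimensional, incompressible and inviscid fluid of unit density and infinite depth, which moves under gravity beneath a free surface. Its velocity $(u,v)$ and pressure $P$ obey
\begin{equation}\label{E:euler}
u_x+v_y=0,\qquad u_t+uu_x+vu_y=-P_x,\qquad v_t+uv_x+vv_y=-P_y-g.
\end{equation}
The surface is carried by the flow, $P=0$ on it, and the motion dies out at great depth. A \emph{Stokes wave} is a periodic and symmetric solution which travels at a constant speed and has one crest and one trough per period.

Stokes \cite{Sto80} predicted that these waves culminate in a highest one, whose crest is a stagnation point and a corner of $120^\circ$. For irrotational flow the limiting wave was constructed by Toland \cite{Tol78} and McLeod \cite{McL97}, and the corner was established by Amick, Fraenkel and Toland \cite{AFT82} and by Plotnikov \cite{Plo02}.

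With vorticity, global continua of waves were obtained by Constantin and Strauss \cite{CS04} in finite depth and by Hur \cite{Hur06,Hur11} on deep water; see \cite{GWYZ25} for piecewise smooth vorticity. Along the continuum of \cite{Hur11}, either the wave speed $c$ is unbounded or $u$ comes arbitrarily close to $c$ somewhere, and it is conjectured there that the latter is the case. Even so, one is far from a highest wave, for $u=c$ also holds where a smooth profile has a vertical tangent.

Much is known about the shape of a rotational extreme wave if one is given; see Varvaruca \cite{Var09}, Varvaruca and Weiss \cite{VW12}, and the recent works \cite{DPY26,DY26}. Existence is another matter. The constructions of Varvaruca \cite{Var09} and of Kozlov and Lokharu \cite{KL23} are for finite depth and for \emph{favorable} vorticity, $v_x-u_y\leq0$, in which case maximum principles prevent the profile from overturning (see also \cite{SW16}). With \emph{adverse} vorticity, overturning does occur \cite{HW22,DDMW24,CH26}. The global theories of Constantin, Strauss and Varvaruca \cite{CSV16} and of Wahl\'en and Weber \cite{WW24}, in finite depth, permit it, but they do not produce a limiting wave. Computations for constant vorticity \cite{DH19} suggest that a corner eventually forms nevertheless.

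\medskip

\noindent{\bf The main results.}
Theorem \ref{T:main} states that \emph{for every vorticity function} which decays with depth, and for all wavelengths above a threshold, the waves bifurcating from a shear flow reach an extreme wave with a corner of $120^\circ$. Nothing is assumed about the sign, the monotonicity or the size of the vorticity. The threshold is an absolute constant times the variation of the Bernoulli head, measured as a height.

Theorem \ref{T:general} treats any wavelength at which bifurcation occurs. If profiles are allowed to cross themselves, the only obstruction to reaching the corner is that $c$ tends to the value at which the underlying shear flow stagnates. In particular $c$ is bounded, as conjectured in \cite{Hur11}.

Theorem \ref{T:over} shows that, for suitable smooth vorticities, the highest wave overhangs. Thus Theorem \ref{T:main} is out of reach of any theory confined to flows with $u<c$.

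\medskip

\noindent{\bf Ideas of the proof.}
Following \cite{CSV16,WW24}, we map the fluid conformally onto a half-plane. The problem becomes a compact fixed point equation in the spirit of Nekrasov's, and Rabinowitz's theorem applies (Section \ref{S:existence}). The main work lies in the a priori estimates of Section \ref{S:properties}, which rest on two facts.

First, the inclination $\theta$ of the flow and the dynamic pressure satisfy Cauchy--Riemann equations whose only coefficient is the square of the flow speed. The resulting equation for $\theta$ was used by Hamel and Nadirashvili \cite{HN19}, and its relation to the pressure by Gui, Xie and Xu \cite{GXX24}, to study rigidity in fixed domains. We show that for a Stokes wave the system leads to an exact identity (Lemma \ref{L:hodograph}). Together with a geometric stability inequality akin to that of \cite{SZ98}, it yields bounds which involve only the primitive of the vorticity, and which survive overturning and closed streamlines. In particular, a long wave can overturn only near the crest.

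Second, the weight of any part of the fluid must be borne by the flux of momentum across its base. This excludes thin necks, and a blow-up argument then shows that the crest is the only place where smoothness can be lost. The angle there is found by means of the monotonicity formula of Varvaruca and Weiss \cite{VW11,VW12}.

\section{Formulation and the main results}

\subsection{The vorticity-stream function formulation}
In the frame moving with the wave, let $\psi_y=u-c$ and $\psi_x=-v$. As in \cite{Hur11}, we seek a fluid region $\Omega$ with free surface $S$ and a function $\psi$, even and $2L$-periodic in $x$, such that
\begin{equation}\label{E:stream}
\begin{gathered}
-\Delta\psi=\gamma(\psi)\ \text{ in }\Omega,\qquad \psi=0\ \text{ and }\ |\nabla\psi|^2+2gy=0\ \text{ on }S,\\
\nabla\psi\to(0,-c)\quad\text{as }y\to-\infty.
\end{gathered}
\end{equation}
Throughout, the vorticity function satisfies
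\begin{equation}\label{E:gamma}
\gamma\in C^{1+\alpha}([0,\infty)),\qquad |\gamma(r)|+|\gamma'(r)|=O(r^{-2-\rho})\quad\text{as }r\to\infty,
\end{equation}
for some $\alpha,\rho\in(0,1)$. Apart from the decay of $\gamma'$, this is the class of \cite{Hur11}. Let
\begin{gather*}
\Gamma(r)=\int_0^r\gamma(r')\,dr',\qquad \Gamma_\infty=\lim_{r\to\infty}\Gamma(r),\qquad \Gs=\sup_{r\geq0}\Gamma(r),\\
E=\sup_{r\geq 0}|\Gamma(r)|,\qquad c_*=(2\Gs-2\Gamma_\infty)^{1/2}.
\end{gather*}
We write $q=|\nabla\psi|$ and $W=\frac12q^2+\Gamma(\psi)$. Then $P=-W-gy$, so that $E$ measures how much the Bernoulli head $P+\frac12q^2+gy$ varies among streamlines.

For $c>c_*$ there is a shear flow under a flat surface whose speed on the streamline $\psi=r$ is $a_c(r)=(c^2+2\Gamma_\infty-2\Gamma(r))^{1/2}$. For $c\geq c_*$ and $n\geq1$, let
\[
\DD_n(c)=\inf\Big\{\int_0^\infty\big(a_c^3(v')^2+(n\pi/L)^2a_cv^2\big)dr:\ v\in H^1(0,\infty),\ v(0)=1\Big\}.
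\]

Let $H=\{w=\xi+i\eta:\eta<0\}$. We describe $\Omega$ by a map $Z=X+iY$ on $\Hb$ with
\[
Z'=e^F,\qquad Z(-\bar w)=-\overline{Z(w)},
\]
where $F$ is holomorphic in $H$, is $2L$-periodic, and tends to zero as $\eta\to-\infty$. With $\Psi=\psi\circ Z$, even and $2L$-periodic in $\xi$, the problem reads
\begin{equation}\label{E:conf}
\begin{gathered}
\Delta\Psi+|Z'|^2\gamma(\Psi)=0\ \text{ in }H,\qquad \Psi+c\eta\ \text{ is bounded},\\
\Psi=0\quad\text{and}\quad -\Psi_\eta=|Z'|\sqrt{-2gY}>0\quad\text{on }\partial H.
\end{gathered}
\end{equation}
Here $Z$ and $\Psi$ are of class $C^{3+\alpha}$ up to the boundary. A solution is \emph{embedded} if $Z$ is injective on $\Hb$, in which case it solves \eqref{E:stream}. In any case $Z$ is locally invertible, so $\psi_x$, $q$, $W$ and $P$ may be regarded as functions on $\Hb$.

A \emph{monotone wave} is a solution of \eqref{E:conf} such that $c>c_*$, $\Psi>0$ in $H$, and $-\psi_x/\sin(\pi\xi/L)$ extends to a positive continuous function on $\Hb$. Thus every streamline descends from $\xi=0$ to $\xi=L$. No sign is imposed on $\psi_y$: the profile may overhang, and there may be eddies beneath the crest.

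An \emph{extreme wave} is defined in the same way, except that $Z$ and $\Psi$ are merely continuous at the crests $w\in2L\mathbb Z$, the other conditions are required only off the crests, and $Z(0)=0$. Thus $q\to0$ at the crest. Convergence to an extreme wave means convergence of $c$, and of $(Z,\Psi)$ in $C^3_{loc}(\Hb\setminus2L\mathbb Z)$. An extreme wave has a \emph{corner of $120^\circ$} if
\begin{equation}\label{E:corner}
\lim_{\xi\to0+}\frac{X(\xi)}{|Y(\xi)|}=\sqrt3.
\end{equation}

\subsection{The main results}

\begin{theorem}\label{T:main}
There is an absolute constant $\varepsilon_0>0$ with the following property. Let $\gamma$ satisfy \eqref{E:gamma}, and let $E\leq\varepsilon_0gL$. Then there is a connected set $\CC$ of solutions of \eqref{E:stream} such that
\begin{enumerate}
\item[(i)] $\CC$ consists of one shear flow and of embedded monotone waves;
\item[(ii)] a sequence in $\CC$ converges to an embedded extreme wave with a corner of $120^\circ$.
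\end{enumerate}
\end{theorem}

For any given $\gamma$, the hypothesis holds for all large $L$. Some restriction on $L$ is necessary whenever $\Gs>0$; see Remark \ref{R:short}. The constant $\varepsilon_0$ is obtained by compactness, and we have no numerical value for it.

\begin{theorem}\label{T:general}
Let $\gamma$ satisfy \eqref{E:gamma}, and let $L>0$ be such that $\DD_1(c_*)<g$. Then there is a connected set $\CC$ of solutions of \eqref{E:conf}, consisting of one shear flow and of monotone waves, on which
\begin{equation}\label{E:speed}
c^2\leq\sup q^2\leq C(gL+E)
\end{equation}
with an absolute constant $C$, and for which at least one of the following holds:
\begin{enumerate}
\item[(a)] a sequence in $\CC$ converges to an extreme wave with a corner of $120^\circ$;
\item[(b)] $\inf_{\CC}c=c_*$.
\end{enumerate}
\end{theorem}

The condition $\DD_1(c_*)<g$ says that some shear flow with $c>c_*$ supports a linear wave of period $2L$. It is implied by the bifurcation condition of \cite[Theorem 2.1]{Hur11}, as one sees by taking $v=e^{-r}$. The bound \eqref{E:speed} holds for every monotone wave, and hence also on the continuum constructed there. For general $L$ we claim neither that the waves remain embedded nor that (b) can be excluded.

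\begin{theorem}\label{T:over}
There are a smooth, compactly supported $\gamma\geq0$ and an $L$ satisfying the hypothesis of Theorem \ref{T:main} for which the extreme wave overhangs; that is, $X$ is not monotone on $0<\xi<L$. The same is then true of the smooth waves in $\CC$ close to it.
\end{theorem}

\subsection{The fluid region}
By scaling we assume, until Section \ref{S:over}, that $g=1$ and $L=\pi$. This replaces $E$ by $\pi E/(gL)$. The letter $C$ denotes absolute constants, and $K$ denotes constants that depend only on $\gamma$. Let
\[
R=(0,\pi)\times(-\infty,0),\qquad T=(0,\pi)\times\{0\},\qquad V=-\psi_x.
\]
By \eqref{E:gamma} and the Schauder estimates, $\nabla\psi\to(0,-c)$ and $\nabla^2\psi\to0$ as $\eta\to-\infty$. Hence $W\to W_\infty:=\frac12c^2+\Gamma_\infty$, and $W_\infty>\Gs$ since $c>c_*$. Where $q>0$, define the inclination $\theta$ by
\[
-\nabla\psi=q(\sin\theta,\cos\theta).
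\]
On $\partial H$ we have $\theta=-\operatorname{Im}F$, the outward normal is $\nu=(\sin\theta,\cos\theta)$, and
\begin{equation}\label{E:surface}
W=-Y,\qquad dW=\sin\theta\,ds=|Z'|\sin\theta\,d\xi.
\end{equation}
Let $d_0=-Y(0)$ and $d_1=-Y(\pi)$ be the depths of the crest and of the trough below the level $y=0$.

\begin{lemma}\label{L:region}
Suppose that a solution of \eqref{E:conf} has $c>c_*$, $\Psi\geq0$ and $V/\sin\xi>0$ on $\Hb$.
\begin{enumerate}
\item[(i)] $0<\theta<\pi$ in $R\cup T$, and $Z$ maps $R$ conformally onto
\[
D=\{(x,-d):\ d>d_0,\ 0<x<b(d)\},
\]
where $b$ is continuous, $b(d_0)=0$, $b>0$ on $(d_0,\infty)$, and $b=\pi$ on $[d_1,\infty)$.
\item[(ii)] On the side $\xi=\pi$ we have $W>W_\infty$ and $\psi_y<0$. On the side $\xi=0$ we have $W<W_\infty$, and $\psi_y<0$ wherever $W>\Gs$.
\item[(iii)] $\Psi>0$ in $H$, and $\psi(x,-d)\geq(c^2-c_*^2)^{1/2}(d-d_1)$ for $d\geq d_1$.
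\end{enumerate}
\end{lemma}

\begin{proof}
(i) Since $V=q\sin\theta>0$ and $\theta=0$ at the crest, $0<\theta<\pi$. By \eqref{E:surface}, $Y$ decreases strictly along $T$. From a point of $T$, follow in $\overline R$ the integral curve of $-\partial_x$. Along it $Y$ is constant, $X$ decreases at unit rate and $\Psi$ increases. So it leaves $R$ in finite time, neither through $T$ nor through the side $\xi=\pi$, where $Y\leq-d_1$. It therefore ends on $\xi=0$, where $X=0$. Thus $X>0$ on $T$, the map $Z$ is injective on $\partial R$, and the argument principle applies.

(ii) On both sides $\psi_x=\psi_{xy}=0$, whence $W_y=-\psi_y\psi_{xx}$. Moreover $\psi_y\neq0$ wherever $W>\Gs$. On $\xi=\pi$ we have $\psi_{xx}>0$. Starting from great depth, $W$ thus increases upward, and $\psi_y$ never vanishes. On $\xi=0$ we have $\psi_{xx}<0$. If $W>\Gs$ and $\psi_y>0$ at some point, both inequalities persist up to the crest, where $\psi_y<0$; this is impossible. If $W>\Gs$ and $\psi_y<0$, then $W$ increases downward to $W_\infty$.

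(iii) On $\xi=\pi$ we have $\psi_y^2\geq2(W_\infty-\Gs)=c^2-c_*^2$, and $\psi$ decreases with $x$ in $D$.
\end{proof}

A monotone wave is therefore embedded if and only if $b<\pi$ on $(d_0,d_1)$.

\section{Existence theory}\label{S:existence}

\subsection{Reduction to an operator equation}
Extend $\gamma$ to a $C^{1+\alpha}$ function on $\mathbb R$. Let $\mathcal X$ be the Banach space of triples $(\tau,\Phi,\sigma)$, where $\tau\in C^\alpha(\mathbb R)$ has mean zero, $\Phi$ is bounded and continuous on $\Hb$, both are even and $2\pi$-periodic in $\xi$, and $\sigma\in\mathbb R$. To $\tau=\sum_{n\geq1}a_n\cos n\xi$ associate $F=\sum a_ne^{-inw}$, and fix $Z$ by $X(0)=0$ and $\langle Y\rangle=-e^\sigma$, where $\langle\cdot\rangle$ is the mean over $\partial H$. Let $\Phi^\sharp$ be the bounded solution of
\[
-\Delta\Phi^\sharp=|Z'|^2\gamma(\Phi-c\eta)\ \text{ in }H,\qquad\Phi^\sharp=0\ \text{ on }\partial H.
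\]
On $\partial H$ put $J=c-\Phi^\sharp_\eta$ and $\ell=\log J-\frac12\log(-2Y)$. On the open set $\mathcal O\subset\mathbb R\times\mathcal X$ where $c>c_*$, and where $J>0$ and $Y<0$ on $\partial H$, define
\[
\mathcal K(c;\tau,\Phi,\sigma)=\big(\ell-\langle\ell\rangle,\ \Phi^\sharp,\ \sigma+\langle\ell\rangle\big).
\]
The fixed points of $\mathcal K(c;\cdot)$ are the solutions of \eqref{E:conf}, with $\Psi=\Phi-c\eta$. The Schauder estimates give them $C^{3+\alpha}$ bounds, locally uniformly in $\mathcal O$.

For $\rho'>0$, the Green operator takes functions bounded by $(1+|\eta|)^{-2-\rho'}$ to a set which is bounded in $C^{1+\beta}(\Hb)$ for every $\beta<1$, and whose elements converge uniformly as $\eta\to-\infty$. Hence $\mathcal K$ is compact on bounded sets on which $c-c_*$, $J$ and $-Y$ are bounded away from zero. By \eqref{E:gamma} it has a continuous derivative $D\mathcal K$ with respect to $(\tau,\Phi,\sigma)$. Since $\Phi$ is allowed a nonzero limit at depth, the loss of the Fredholm property met in \cite{Hur11} does not arise.

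\subsection{Local bifurcation}
The \emph{trivial} solutions have $\tau=0$ and $\Psi=\Psi_c(\eta)$, where $\Psi_c'=-a_c(\Psi_c)$ and $\Psi_c(0)=0$. Their surface speed is $q_0=a_c(0)$. They are the only solutions with $V\equiv0$.

The function $\DD_n(c)$ is continuous in $c$, strictly increasing in $c$ and $n$ for $c>c_*$, and at least $c^2-c_*^2$. So if $\DD_1(c_*)<1$, there is a unique $c_0>c_*$ with $\DD_1(c_0)=1$. As a function of $\eta$, the minimizer $v_n>0$ for $\DD_n(c)$ is the unique bounded solution of
\begin{equation}\label{E:vn}
\big((\Psi_c')^2v_n'\big)'=n^2(\Psi_c')^2v_n,\quad v_n(0)=1;\qquad\text{and}\quad q_0^2v_n'(0)=\DD_n(c).
\end{equation}

\begin{lemma}\label{L:index}
The Leray--Schauder index of the trivial solution changes sign at $c=c_0$.
\end{lemma}

\begin{proof}
The operator $I-D\mathcal K$ preserves Fourier modes in $\xi$. On the mode $n=0$ it is invertible. Indeed, the bounded solutions of $\varphi''+\gamma'(\Psi_c)\varphi=0$ are multiples of $\Psi_c'$, which does not vanish at $\eta=0$, and $\partial_\sigma\langle\ell\rangle=-\frac12$.

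For $n\geq1$ consider the variation $(a\cos n\xi,\varphi(\eta)\cos n\xi,0)$. It changes $Y$ by $(a/n)e^{n\eta}\cos n\xi$. The second component of $I-D\mathcal K$ vanishes if and only if
\[
\varphi''-n^2\varphi+\gamma'(\Psi_c)\varphi=-2a\gamma(\Psi_c)e^{n\eta},\qquad\varphi(0)=0.
\]
The unique bounded solution is $\varphi=(a/n)\Psi_c'\,(e^{n\eta}-v_n)$. The first component then has the coefficient
\[
a+\frac{\varphi'(0)}{q_0}-\frac{a}{nq_0^2}=\frac{a}{nq_0^2}\big(\DD_n(c)-1\big).
\]
For $c$ near $c_0$, the operator is thus invertible on the complement of the mode $n=1$. On that mode it is invertible in $\varphi$, and its scalar Schur complement changes sign at $c_0$.
\end{proof}

\subsection{Global bifurcation}

\begin{proposition}\label{P:global}
If $\DD_1(c_*)<1$, there is a connected set $\CC$ of solutions, closed in $\mathcal O$ and not compact, which consists of the trivial solution at $c_0$ and of monotone waves.
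\end{proposition}

\begin{proof}
Let $\widehat\CC$ be the component, through the trivial solution at $c_0$, of the closure in $\mathcal O$ of the nontrivial solutions. By Lemma \ref{L:index} and Rabinowitz's theorem \cite{Rab71} (see also \cite[Section II.3]{Kie12}), $\widehat\CC$ either is not compact or contains another trivial solution.

For any solution, $\Delta V+kV=0$ in $H$ with $k=|Z'|^2\gamma'(\Psi)$. On the surface, differentiation of Bernoulli's condition gives $q^2\theta_\nu=\sin\theta$ (see \eqref{E:theta} below). Hence $V=q\sin\theta$ satisfies
\[
V_\nu=(q_\nu/q+q^{-2}\cos\theta)V.
\]
The function $U=V/\sin\xi$ satisfies the same Robin condition, and
\[
U_{\xi\xi}+2\cot\xi\,U_\xi+U_{\eta\eta}+(k-1)U=0.
\]
With $\xi$ as the polar angle, this is an elliptic equation on $\mathbb S^3\times(-\infty,0]$, a manifold without corners. By the strong maximum principle and Hopf's lemma, $U\geq0$ implies $U>0$ or $U\equiv0$. Furthermore, $U\to0$ as $\eta\to-\infty$, and $k<\frac12$ for $\eta\leq-M$, where $M$ is locally uniform in $\mathcal O$. So the maximum principle holds below $\eta=-M$.

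Let $\mathcal N^\pm$ be the set of nontrivial solutions with $\Psi>0$ in $H$ and $\pm U>0$ on $\Hb$. Translation by $\pi$ interchanges the two sets. By the preceding remarks and Lemma \ref{L:region}(iii), each is open and closed among the nontrivial solutions.

Suppose that nontrivial solutions converge to the trivial solution at some $c$, and normalize them by $\sup|U|=1$. The supremum is attained in $\eta\geq-M$. By the Schauder estimates, a subsequence of the functions $V$ converges in $C^2_{loc}(\Hb)$ to a nonzero bounded solution of the limiting Robin problem. By \eqref{E:vn}, this is a combination of the functions $-\Psi_c'v_n\sin n\xi$ with $\DD_n(c)=1$. If $c=c_0$, only $n=1$ occurs, so the solutions eventually lie in $\mathcal N^+\cup\mathcal N^-$. Conversely, if they lie in $\mathcal N^+\cup\mathcal N^-$, the limit has one sign in $R$. Then $n=1$ occurs, and $c=c_0$.

It follows that $\widehat\CC$ consists of the bifurcation point and of elements of $\mathcal N^\pm$. Hence it is not compact. Let $\CC$ be its image under the continuous map which translates the elements of $\mathcal N^-$ by $\pi$ and fixes the others.
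\end{proof}

\section{Properties of monotone waves}\label{S:properties}

All statements in this section concern an arbitrary monotone wave, embedded or not.

\subsection{A hodograph identity}
Since $q^2\nabla\theta=\psi_y\nabla\psi_x-\psi_x\nabla\psi_y$, the equation for $\psi$ gives
\begin{equation}\label{E:CR}
W_x=q^2\theta_y,\qquad W_y=-q^2\theta_x.
\end{equation}
These relations are conformally invariant, so they hold in $(\xi,\eta)$ as well. In particular $\nabla W\cdot\nabla\theta=0$ and $|\nabla W|=q^2|\nabla\theta|$. Together with \eqref{E:surface} they give, in the physical variables,
\begin{equation}\label{E:theta}
\operatorname{div}(q^2\nabla\theta)=0\ \text{ in }D,\qquad q^2\theta_\nu=\sin\theta\ \text{ on }S.
\end{equation}

\begin{lemma}[Hodograph identity]\label{L:hodograph}
For every Borel function $h(W,\theta)\geq0$ which vanishes for $W\leq\Gs$,
\begin{equation}\label{E:hodograph}
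\iint_Rh(W,\theta)\,q^2|\nabla\theta|^2\,d\xi d\eta=\int_T\Big(\int_0^\theta h(W,t)\,dt\Big)dW.
\end{equation}
Consequently $W\leq d_1$ everywhere, and $W\geq d_0$ everywhere if $d_0>\Gs$.
\end{lemma}

\begin{proof}
It suffices to take $h=\chi'(W)f'(\theta)$, where $\chi$ and $f$ are smooth, $\chi$ vanishes in a neighborhood of $(-\infty,\Gs]$, and $f(0)=0$. The form $\chi(W)\,df(\theta)$ vanishes near stagnation points. By \eqref{E:CR} its exterior derivative is $hq^2|\nabla\theta|^2d\xi\wedge d\eta$. In Stokes' formula the vertical sides contribute nothing, because $\theta$ is locally constant on them, and the contribution from great depth tends to zero. There remains $-\int_T\chi(W)\,df(\theta)$. This equals $\int_Tf(\theta)\chi'(W)\,dW$, since $\theta=0$ at both ends of $T$.

Now $d_0\leq W\leq d_1$ on $T$, and $d_1>\Gs$ by Lemma \ref{L:region}. So \eqref{E:hodograph} shows that $\nabla W=0$ on the sets $\{W>d_1\}$ and $\{\Gs<W<d_0\}$. The last assertions follow because $R$ is connected.
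\end{proof}

\subsection{Bounds for the velocity and the width}

\begin{lemma}[Upper bounds]\label{L:upper}
If $\delta\geq4E$ and $0<\delta\leq d_1$, then
\begin{equation}\label{E:L2}
\int_{T\cap\{W>\delta\}}|Z'|^2d\xi\leq C(d_1/\delta)^C.
\end{equation}
Moreover $d_1\leq C(1+E)$, and \eqref{E:speed} holds.
\end{lemma}

\begin{proof}
Where $W\geq\delta/2$ we have $W\leq q^2\leq3W$. Let $\chi(W)$ increase linearly from $0$ at $W=\delta/2$ to $1$ at $W=\delta$, and be constant otherwise. Let $\phi=\chi(W)\theta$. By Lemma \ref{L:region}(ii), $\phi$ vanishes on the vertical sides of $R$. By \eqref{E:CR} and \eqref{E:hodograph},
\[
\iint_R|\nabla\phi|^2\leq C\iint_{\{W>\delta/2\}}\frac{q^2}{W}|\nabla\theta|^2\leq C\log(2d_1/\delta).
\]
This bounds the $\dot H^{1/2}$ norm of the odd periodic extension of $\phi|_T$, and hence that of its conjugate function $\tilde\phi$. The Lebedev--Milin inequality \cite[Chapter 5]{Dur83} states that $\log\langle e^f\rangle\leq C\|f\|^2_{\dot H^{1/2}}$ if $\langle f\rangle=0$. Thus $\langle e^{2\tilde\phi}\rangle\leq C(d_1/\delta)^C$. On the other hand,
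\[
\log|Z'(\xi)|=\frac1\pi\,\mathrm{p.v.}\!\int_0^\pi\frac{\theta(t)\sin t}{\cos\xi-\cos t}\,dt.
\]
On $T$, the function $\theta-\phi$ is nonnegative and is supported in the initial interval where $W\leq\delta$. If $\xi$ lies to the right of that interval, the kernel is negative on it. So $|Z'|\leq e^{\tilde\phi}$ on $T\cap\{W>\delta\}$, and \eqref{E:L2} follows.

To bound $d_1$, we may assume $d_1\geq8E$ and take $\delta=d_1/2$. If $d_0\leq d_1/2$, then \eqref{E:surface} and \eqref{E:L2} give $d_1/2\leq C$. Otherwise $q^2\geq W\geq d_0>d_1/2$ everywhere, $\theta$ vanishes on the vertical sides, and \eqref{E:L2} applies to all of $T$. By \eqref{E:hodograph} and the trace inequality,
\[
\frac{d_1}2\iint_R|\nabla\theta|^2\leq\int_T\theta\sin\theta\,|Z'|\,d\xi\leq C\|\theta\|_{L^4(T)}^2\leq C\iint_R|\nabla\theta|^2.
\]
As $\theta$ is not constant, $d_1\leq C$. Finally, $q^2=2W-2\Gamma(\psi)\leq2d_1+2E$.
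\end{proof}

\begin{lemma}[The surface is not too flat]\label{L:width}
There is an absolute constant $C_0$ with the following property. Let $d_0<d\leq d_1$ and $0<l\leq\min(\pi,b(d))$. Suppose that $m\geq0$ and that $\Gamma(\psi)\geq-m$ in $D\cap\{y\geq-d-l\}$. Then $l\leq C_0(d+m)$. In particular,
\begin{equation}\label{E:width}
\min(\pi,b(d))\leq C_0(d+E),\qquad d_1\geq\pi/C_0-E.
\end{equation}
\end{lemma}

\begin{proof}
Let $\zeta$ be a Lipschitz function with compact support in $Z(R\cup T)\cap\{y\geq-d-l\}$. On its support $W+m\geq\frac12q^2>0$. Test \eqref{E:theta} with $\zeta^2(\cot\theta)_+/(W+m)$. Since $\nabla W\cdot\nabla\theta=0$,
\begin{align*}
\int_S\frac{\zeta^2(\cos\theta)_+}{W+m}\,ds
&=\iint_{\{\theta<\pi/2\}}\frac{q^2}{W+m}\Big(2\zeta\cot\theta\,\nabla\zeta\cdot\nabla\theta-\frac{\zeta^2|\nabla\theta|^2}{\sin^2\theta}\Big)\\
&\leq2\iint_D|\nabla\zeta|^2.
\end{align*}
By approximation we may take
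\[
\zeta=\sin(\pi x/l)\,\min\big(1,(y+d+l)_+/l\big)\quad\text{for }0<x<l,
\]
and $\zeta=0$ for $x\geq l$. The part of the surface above depth $d$ runs from $x=0$ to $x=b(d)\geq l$, and $\cos\theta\,ds=dx$ on it. Hence $l/(2(d+m))\leq C(1+d/l)$, which proves the claim. For \eqref{E:width} take $m=E$, and recall that $b(d_1)=\pi$.
\end{proof}

\begin{lemma}[Bounds near the crest]\label{L:crest}
We have $q^2\leq K|y|$ and $\psi\leq K|y|^{3/2}$. There is $d_*>0$, depending only on $\gamma$, such that $d_1>d_*$ and $b(d)\leq2C_0d$ for $d_0<d\leq d_*$.
\end{lemma}

\begin{proof}
By \eqref{E:speed}, $\Delta(\frac12q^2)=|\nabla^2\psi|^2-\gamma'(\psi)q^2\geq-K$. So $\frac12q^2+K_1Y^2+K_2Y$ is subharmonic for suitable $K_1$ and any $K_2$. Note that $-d_1\leq Y-\eta<0$. If $K_2$ is large, the function is therefore nonpositive on $\eta=0$, where $\frac12q^2=-Y$, and on $\eta=-1$. This proves $q^2\leq K|y|$ for $\eta\geq-1$. For $\eta<-1$ it follows from \eqref{E:speed}. Integrating down from the crest gives $\psi(x,y)\leq\psi(0,y)\leq K|y|^{3/2}$.

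Suppose that $d\leq d_1$ is small and $b(d)\geq2C_0d$. Then Lemma \ref{L:width} applies with $l=2C_0d$ and $m=Kd^{3/2}<d$, and it gives a contradiction. In particular $d_1$ cannot be small, since $b(d_1)=\pi$.
\end{proof}

\subsection{Regularity}

\begin{lemma}[No thin necks]\label{L:neck}
Let $a\in\mathbb R$ and $0<s<1$, and let $B_s=H\cap\{|w-a|<s\}$. Then
\[
\iint_{B_s}|Z'|^2\,d\xi d\eta+\int_{a-s}^{a+s}q|Z'|\,d\xi\leq\frac K{\log(1/s)}.
\]
\end{lemma}

\begin{proof}
Let $A(s)$ be the first integral, and let $\Lambda(s)$ be the length of the image of the semicircle $H\cap\{|w-a|=s\}$. By the Schwarz inequality, $\Lambda^2\leq\pi sA'$. With $\mathbf u=(\psi_y,-\psi_x)$, the vertical component of \eqref{E:euler} reads
\[
\operatorname{div}\big(-\psi_x\mathbf u+(0,P)\big)=-1.
\]
This vector field has no flux through the free surface, and it is bounded by $K$ for $\eta\geq-1$. Hence $A\leq K\Lambda$. So $A^2\leq KsA'$, and integration from $s$ to $1$ gives $A(s)\leq K/\log(1/s)$.

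Next, $\int_s^{\sqrt s}\Lambda(t)^2\,dt/t\leq\pi A(\sqrt s)$. So $\Lambda(t)\leq K/\log(1/s)$ for some $t\in(s,\sqrt s)$. Integrating the equation for $\Psi$ over $B_t$, we obtain
\[
\int_{a-t}^{a+t}q|Z'|\,d\xi\leq A(t)\sup|\gamma|+\Lambda(t)\sup q\leq K\Lambda(t).\qedhere
\]
\end{proof}

\begin{lemma}[Regularity away from surface stagnation]\label{L:regular}
Let $0<\delta<1$. If $W\geq\delta$ on the interval $|\xi-\xi_0|\leq\delta$ of $\partial H$, then $|F'|$ is bounded in $\Hb\cap\{|w-\xi_0|\leq\delta/2\}$ by a constant depending only on $\gamma$ and $\delta$.
\end{lemma}

\begin{proof}
Suppose not. Then there is a sequence of waves and of points $\xi_j$ for which the maximum of $(\delta-|w-\xi_j|)|F_j'(w)|$ over $\Hb\cap\{|w-\xi_j|\leq\delta\}$ tends to infinity. Let it be attained at $w_j$, and let $s_j=1/|F_j'(w_j)|$, so that $s_j\to0$. Since $|\operatorname{Im}F_j|\leq\pi$, we have $|F_j'|\leq C/|\eta|$, whence $|\operatorname{Im}w_j|\leq Cs_j$. Put $a_j=\operatorname{Re}w_j$, $r_j=s_j|Z_j'(a_j)|$, and
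\[
\tilde F_j(w)=F_j(a_j+s_jw)-\operatorname{Re}F_j(a_j),\qquad\tilde\Psi_j(w)=r_j^{-1}\Psi_j(a_j+s_jw).
\]
Then $|\tilde F_j'|\leq2$ on half-discs which exhaust $\Hb$, and $|\tilde F_j'|=1$ at a point of a fixed compact set. In particular $\iint_{B_{s_j}}|Z_j'|^2\geq r_j^2/C$, and Lemma \ref{L:neck} gives $r_j\to0$.

We have
\[
|\nabla\tilde\Psi_j|=q_j|e^{\tilde F_j}|,\qquad\Delta\tilde\Psi_j=-r_j\gamma(r_j\tilde\Psi_j)|e^{\tilde F_j}|^2.
\]
By the Schauder estimates, a subsequence of $\tilde\Psi_j$ converges in $C^{2+\alpha}_{loc}(\Hb)$. The limit is nonnegative, harmonic and zero on $\partial H$, so it is a multiple of $\eta$. On $\partial H$, the rescaled speed $q_j=(-2Y_j)^{1/2}$ converges in $C^{1+\alpha}_{loc}$ to a positive constant, because $r_j\to0$ and $W_j(a_j)\geq\delta$. Hence
\[
\operatorname{Re}\tilde F_j=\log\big(-\partial_\eta\tilde\Psi_j/q_j\big)
\]
converges to a constant in $C^{1+\alpha}_{loc}(\partial H)$. Therefore a subsequence of $\tilde F_j$ converges in $C^1_{loc}(\Hb)$. The limit has constant real part on $\partial H$ and bounded imaginary part. By reflection and Liouville's theorem it is constant, a contradiction.
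\end{proof}

\subsection{Long waves}
When $E$ is small, the vorticity may still be large, and Lemma \ref{L:regular} is not uniform. The next result uses only the estimates with absolute constants.

\begin{proposition}\label{P:long}
For each $\delta>0$ there is $\varepsilon>0$, independent of $\gamma$, such that every monotone wave with $E\leq\varepsilon$ satisfies
\[
c^2\geq10\,\varepsilon\qquad\text{and}\qquad\theta<\pi/2\ \text{ on }T\cap\{W\geq\delta\}.
\]
\end{proposition}

\begin{proof}
Consider any sequence of vorticity functions and monotone waves with $E_j\to0$. It suffices to show, for a subsequence, that $\liminf c_j>0$ and that the second assertion holds for large $j$.

\emph{Step 1: an irrotational limit.} By Lemma \ref{L:upper} and \eqref{E:width}, the trough depths lie between two positive absolute constants. By \eqref{E:surface} and \eqref{E:L2}, the functions $\max(W_j,\delta')$ are equicontinuous on $\overline T$ for every $\delta'>0$. So along a subsequence $W_j\to W$ uniformly on $\overline T$, where $W$ is nondecreasing and $W(\pi)>0$.

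Choose $\delta_j\to0$ with $\delta_j>2E_j$, and define
\[
f_j=\big(\sqrt{2(W_j)_+}-\sqrt{2\delta_j}\big)_+\,e^{i\theta_j}
\]
on $\Hb$. These functions are bounded and locally Lipschitz. By \eqref{E:CR}, on the set $\{W_j>\delta_j\}$,
\[
|\nabla f_j|\leq Cq_j|\nabla\theta_j|,\qquad
2|\bar\partial f_j|=\Big|\frac{2\Gamma_j(\Psi_j)}{\sqrt{2W_j}}-\sqrt{2\delta_j}\Big|\,|\nabla\theta_j|\leq C\sqrt{\delta_j}\,|\nabla\theta_j|.
\]
By \eqref{E:hodograph}, it follows that
\[
\iint_R|\nabla f_j|^2\leq C,\qquad\iint_R|\bar\partial f_j|^2\leq C\delta_j\log(C/\delta_j)\to0.
\]
So a subsequence converges weakly in $H^1_{loc}(\Hb)$ to a bounded, periodic, holomorphic function $f$, and the traces converge in $L^2_{loc}$ and almost everywhere.

On $T$ we have $|f|^2=2W$. Hence $f\not\equiv0$, and so $W>0$ on $(0,\pi]$. Consequently $\theta_j\to\theta:=\arg f$ almost everywhere on $T$. Then $F_j\to F$ and $Z_j\to Z$ locally uniformly in $H$, where $-\operatorname{Im}F$ is the Poisson integral of $\theta$ and $\eta-Y$ is that of $W$.

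In $R$ we have $\operatorname{Im}f\geq0$. On the vertical sides $f\geq0$, by Lemma \ref{L:region}(ii). Thus $\arg f$ and $-\operatorname{Im}F$ are bounded harmonic functions in $R$ with the same boundary values. Therefore $fZ'$ is a positive constant $\kappa$, and $(Z,-\kappa\eta)$ is an irrotational wave with $q=|f|$. On $\xi=0$, Lemma \ref{L:region}(ii) gives $f_j^2\leq c_j^2+2E_j$. Since $f\to\kappa$ at depth, $\liminf c_j\geq\kappa>0$.

\emph{Step 2: the limit does not overhang.} We use the classical pressure argument (compare \cite{Spi70}). On $\partial H$ we have $\operatorname{Re}F=\log\kappa-\frac12\log(-2Y)$, and $Y$ is H\"older continuous wherever $W>0$. By bootstrapping, $Z$ is smooth up to such boundary points. Since $|f|^2$ is bounded and subharmonic, $\frac12|f|^2\leq\eta-Y$; that is, $P\geq-\eta$. So $P_\nu<0$ on $T$. The horizontal component of \eqref{E:euler} gives
\[
d(q\cos\theta)=-q^{-1}P_\nu\,dW\quad\text{along }T.
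\]
If $W(0)>0$, then $q\cos\theta$ is positive at the crest. If $W(0)=0$, then $q\cos\theta$ tends to zero there, while $W>0$ on $(0,\pi]$. In both cases $q\cos\theta>0$ on $(0,\pi]$. Hence there is $k_0\in(0,\pi/2)$ with $\theta<k_0$ on the compact set $\overline T\cap\{W\geq\delta/4\}$.

\emph{Step 3: a De Giorgi iteration.} Fix $k_\infty\in(k_0,\pi/2)$, and let
\[
k_n=k_\infty-2^{-n}(k_\infty-k_0),\qquad t_n=\delta-2^{-n-1}\delta.
\]
For the $j$-th wave, whose index we now omit, let $A_n$ be the measure of the set $T\cap\{\theta>k_n,\ W>t_n\}$. By Steps 1 and 2, $A_0\to0$ as $j\to\infty$.

Let $\phi_n=\chi_n(W)(\theta-k_n)_+$, where $\chi_n$ rises linearly from $0$ at $t_n$ to $1$ at $t_{n+1}$. For large $j$, this function vanishes on the vertical sides. By the trace inequality, \eqref{E:hodograph} and \eqref{E:L2},
\[
\|\phi_n\|^2_{L^8(T)}\leq C\iint_R|\nabla\phi_n|^2\leq C_14^n\int_{T\cap\{W>t_n\}}(\theta-k_n)_+\,dW\leq C_24^nA_n^{1/2},
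\]
with $C_1$ and $C_2$ independent of $j$ and $n$. On the set defining $A_{n+1}$ we have $\phi_n\geq k_{n+1}-k_n$. Therefore $A_{n+1}\leq C_3^{n+1}A_n^2$, with $C_3$ independent of $j$ and $n$. Once $A_0$ is small enough, $A_n\to0$. Thus $\theta\leq k_\infty$ on $T\cap\{W\geq\delta\}$ for large $j$.
\end{proof}

\section{Proof of the main results}\label{S:proof}

\begin{proof}[Proof of Theorem \ref{T:general}]
Let $\CC$ be as in Proposition \ref{P:global}. The bound \eqref{E:speed} is in Lemma \ref{L:upper}. Suppose that (b) fails, so that $c-c_*$ is bounded away from zero on $\CC$.

\emph{Step 1: approach to stagnation at the crest.} By Lemma \ref{L:region}(iii), $\Psi\geq\mu(|\eta|-d_1)$ on $\CC$ for some fixed $\mu>0$. So $\gamma(\Psi)=O(|\eta|^{-2-\rho})$ uniformly. Suppose that $d_0$ were bounded away from zero. By Lemma \ref{L:regular} and the maximum principle, $F'$ and $F$ would be uniformly bounded. So would $\Phi$ and $\sigma$, while $J=q|Z'|$ and $-Y$ would be bounded away from zero. Then $\CC$ would be compact, which it is not. Hence there is a sequence in $\CC$ whose crest depths tend to zero.

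\emph{Step 2: the limit.} We claim that $\liminf W_j(s)>0$ for each $s\in(0,\pi)$. Otherwise, by Lemma \ref{L:crest}, a subsequence of $Z_j$ tends to zero uniformly on $[-s,s]$. The periodic functions $Z_j-w$ are bounded in the Hardy space $H^2$, since their imaginary parts are bounded and their real parts have mean zero. A weak limit would give a function $Z$ which vanishes on an interval of $\partial H$, and hence identically. This contradicts $Z(w+2\pi)=Z(w)+2\pi$.

By the claim, Lemma \ref{L:regular} and the Schauder estimates, a subsequence converges in $C^3_{loc}(\Hb\setminus2\pi\mathbb Z)$. The limit solves \eqref{E:conf} off the crests, with $c>c_*$. By \eqref{E:surface} and Lemma \ref{L:neck},
\[
\tfrac{2\sqrt2}3\big(W_j(s)^{3/2}-W_j(0)^{3/2}\big)\leq\int_0^sq_j|Z_j'|\,d\xi\leq\frac K{\log(1/s)}.
\]
So in the limit $Y(\xi)\to0$ as $\xi\to0$, and the harmonic function $Y$ is continuous at the crest. The bounds of Lemma \ref{L:crest} pass to the limit. They show that $X$ and $\Psi$ are continuous there as well, and that $Z(0)=0$.

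Since $W$ is not constant on $T$, we have $V\not\equiv0$. As in the proof of Proposition \ref{P:global}, $V/\sin\xi>0$ off the crests. The proof of Lemma \ref{L:region}(i) and (iii) then applies without change. Thus the limit is an extreme wave. Near the origin its fluid region is $\Omega=\{|x|<b(-y),\ y<0\}$, and
\begin{equation}\label{E:growth}
b(d)\leq2C_0d,\qquad q^2\leq K|y|,\qquad0\leq\psi\leq K|y|^{3/2}.
\end{equation}

\emph{Step 3: the angle.} We follow \cite{VW11,VW12}. Extend $\psi$ by zero, and let $\Omega_r=\Omega\cap\{|z|<r\}$ and $\Sigma_r=\Omega\cap\{|z|=r\}$, where $z=(x,y)$. Define
\[
\mathcal M(r)=r^{-3}\iint_{\Omega_r}(q^2-2y)-\tfrac32r^{-4}\int_{\Sigma_r}\psi^2.
\]
The vector fields
\[
\psi\nabla\psi\qquad\text{and}\qquad(z\cdot\nabla\psi)\nabla\psi-\big(\tfrac12q^2-\Gamma(\psi)-y\big)z
\]
have no flux through $S$. Their divergences are $q^2-\psi\gamma(\psi)$ and $2\Gamma(\psi)+3y$. Integrate both over $\Omega_r$; the origin causes no difficulty, by \eqref{E:growth}. The terms containing $\gamma$ or $\Gamma$ are $O(r^{7/2})$, and we obtain
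\[
\mathcal M'(r)=2r^{-3}\int_{\Sigma_r}\Big(\partial_r\psi-\frac{3\psi}{2r}\Big)^2+O(r^{-1/2}).
\]
Since $\mathcal M$ is bounded, the first term on the right is integrable at $r=0$.

The functions $\psi^r(z)=r^{-3/2}\psi(rz)$ are locally uniformly Lipschitz. By the integrability just noted, any limit $\psi^0$ along a sequence $r\to0$ is homogeneous of degree $3/2$. It is also nonnegative, even in $x$, zero for $y\geq0$, and harmonic where it is positive. Each component of $\{\psi^0>0\}$ is therefore a sector of angle $2\pi/3$, and there is room for at most one. So $\Delta\psi^0$ is supported on the two rays $|x|=-\sqrt3\,y$.

Away from the origin, $\Delta\psi^r$ is the measure $\sqrt{2|y|}\,ds$ on the curve $r^{-1}S$, plus a function of size $O(r^{1/2})$. The points $(b(r)/r,-1)$ lie on this curve, and they are bounded by \eqref{E:growth}. Let $z_0$ be a limit point of them, and pass to a subsequence along which $\psi^r\to\psi^0$. The curve crosses each small disc about $z_0$ from near its center to its boundary. Hence $\Delta\psi^0$ gives positive mass to every such disc. It follows that $z_0=(\sqrt3,-1)$, which proves \eqref{E:corner}.
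\end{proof}

\begin{proof}[Proof of Theorem \ref{T:main}]
Let $\delta=\pi/(4C_0)$, and let $\varepsilon$ be given by Proposition \ref{P:long}. Assume that $E\leq\min(\varepsilon,\delta,1/8)$ in the normalized variables. Since $a_{c_*}^2\leq4E$, an exponential trial function gives $\DD_1(c_*)\leq4E<1$. So Theorem \ref{T:general} applies. On $\CC$ we have $c^2\geq10\varepsilon$, whereas $c_*^2\leq4\varepsilon$. Hence (b) fails and (a) holds.

By \eqref{E:width}, every monotone wave in $\CC$ has $d_1>\delta$, and $b(d)\leq\pi/2$ for $d\leq\delta$. By Proposition \ref{P:long}, $\theta\leq\pi/2$ on the part of $T$ at depths $d\geq\delta$, so $b$ is nondecreasing there. Both properties pass to the extreme wave. Since $\theta=0$ at the trough, $b<\pi$ just above it. Thus $b<\pi$ on $(d_0,d_1)$, and all these waves are embedded.
\end{proof}

\begin{remark}\label{R:short}
Suppose that $\Gs>0$, and return to general $g$ and $L$. For an embedded extreme wave which is a limit of monotone waves, Lemma \ref{L:region} and Lemma \ref{L:hodograph} give $gd_1\geq\Gs$ and $q^2\leq2gd_1+2E$. Integrating $-\Delta\psi=\gamma(\psi)$ over the part of $D$ above the trough, we find
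\[
\tfrac23\sqrt{2g}\,d_1^{3/2}\leq\int q\,ds\leq L\big(d_1\sup|\gamma|+\sqrt{2gd_1+2E}\big).
\]
So $L$ is bounded below in terms of $\gamma$ and $g$. For short periods the conclusion of Theorem \ref{T:main} is false.
\end{remark}

\section{Highest waves that overhang}\label{S:over}

The mechanism behind Theorem \ref{T:over} is as follows. A strong layer of adverse vorticity beneath an irrotational one turns the crest into a tall fountain. Its jets carry a fixed flux, so they become thinner as they fall.

\begin{proof}[Proof of Theorem \ref{T:over}]
By scaling take $g=1$. Let $M$ be large, and let $L=M/\varepsilon_0$. Choose $\Gamma$ smooth and nondecreasing, with
\[
\Gamma=0\text{ on }[0,1],\qquad\Gamma(2)>M/2,\qquad\Gamma=M\text{ on }[3,\infty),
\]
and such that $\gamma=\Gamma'\geq M\Gamma$ wherever $\Gamma\leq M/2$. Theorem \ref{T:main} applies. Its extreme wave has $d_1\geq M$, and $q\leq Q:=C\sqrt M$ by \eqref{E:speed}. Let $d_2=\sqrt M$; below we consider only depths $d\leq2d_2$. Since $\Gamma\geq0$, Lemma \ref{L:width} with $m=0$ gives $b(d)\leq C_0d$.

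Suppose that the wave does not overhang, so that $b$ is nondecreasing. Then the reflection of $\Omega\cap\{y>-d\}$ in the line $y=-d$ lies in $\Omega$ for every $d>0$. Since $\psi>0$ in $\Omega$, $\psi=0$ on $S$ and $\gamma$ is Lipschitz, the method of moving planes \cite{BN91}, applied on the cylinder, gives $\psi_y\leq0$ in $\Omega$. Write
\[
D_d=D\cap\{y>-d\},\qquad p(d)=\psi(0,-d),\qquad I(d)=\iint_{D_d}|y|.
\]
Note that $\psi\leq p(d)$ in $D_d$. Integrals from $0$ to $b$ will be taken along $y=-d$.

\emph{Step 1: the vortical layer is not penetrated deeply.} The equation for $\psi$ gives
\begin{equation}\label{E:flux}
\iint_{D_d}\gamma(\psi)+\int_0^b|\psi_y|\,dx=\int_{S\cap\partial D_d}q\,ds,
\end{equation}
and the right side lies between $d^{3/2}/C$ and $Cd^{3/2}$. Integrating in $d$, we obtain
\[
\frac{p(d)^2}{2Q}\leq\int_0^b\psi\,dx\leq Cd^{5/2}.
\]
The balance of horizontal momentum in $D_d$ reads
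\[
\int_0^d\big(t-\Gamma(p(t))+\tfrac12p'(t)^2\big)dt=\int_0^b\psi_x\psi_y\,dx\geq0.
\]
Take $d=2d_2$, and use $0\leq p'\leq Q$. Then
\[
d_2\Gamma(p(d_2))\leq2d_2^2+CQ^{3/2}d_2^{5/4},
\]
so that $\Gamma(p(d_2))\leq CM^{7/8}<M/2$. Therefore $\psi\leq2$ and $\Gamma(\psi)\leq\gamma(\psi)/M$ in $D_{d_2}$. By \eqref{E:flux},
\[
\omega:=2\iint_{D_{d_2}}\Gamma(\psi)\leq CM^{-1/4}.
\]

\emph{Step 2: a lower bound for the width.} Let $1\leq d\leq d_2$. If $p(d)\geq1$, then $b(d)\geq1/Q$. If $p(d)<1$, then $\gamma(\psi)=0$ in $D_d$, and \eqref{E:flux} gives $b(d)\geq1/(CQ)$. Hence
\[
I(d_2/2)\geq d_2^2/(CQ)\geq\omega+1
\]
for large $M$.

\emph{Step 3: a virial inequality.} The balance of vertical momentum, and that of horizontal momentum multiplied by $x$, give
\[
\int_0^b(P+\psi_x^2)\,dx=|D_d|\leq d\,b(d),\qquad
\iint_{D_d}(P+\psi_y^2)=\int_0^bx\psi_x\psi_y\,dx.
\]
The inequality is where the monotonicity of $b$ enters. Integrate the first relation in $d$, and add the second. Since $2P+q^2=2|y|-2\Gamma(\psi)$ and $I'(d)=d\,b(d)$, we find for $d\leq d_2$ that
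\[
I(d)\leq\omega+\int_0^bx\psi_x\psi_y\,dx\leq\omega+Q\,b(d)\,p(d)\leq\omega+\frac{2Q}d\,I'(d).
\]
Integrating from $d_2/2$ to $d_2$, and using Step 2, we conclude that
\[
I(d_2)\geq\exp\big(3d_2^2/(16Q)\big)\geq\exp(\sqrt M/C).
\]
But $I(d_2)\leq Cd_2^3=CM^{3/2}$. For large $M$ this is a contradiction.

So $X_\xi<0$ somewhere on the half-period of the extreme wave. By convergence, the same holds for the smooth waves which approach it.
\end{proof}

\begin{thebibliography}{GWYZ25}

\bibitem[AFT82]{AFT82} C. J. Amick, L. E. Fraenkel and J. F. Toland, \emph{On the Stokes conjecture for the wave of extreme form}, Acta Math. \textbf{148} (1982), 193--214.

\bibitem[BN91]{BN91} H. Berestycki and L. Nirenberg, \emph{On the method of moving planes and the sliding method}, Bol. Soc. Brasil. Mat. \textbf{22} (1991), 1--37.

\bibitem[CH26]{CH26} M. Cadiot and S. Haziot, \emph{Global bifurcation and the constructive existence of overhanging periodic steady water waves}, arXiv:2607.13567.

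\bibitem[CS04]{CS04} A. Constantin and W. Strauss, \emph{Exact steady periodic water waves with vorticity}, Comm. Pure Appl. Math. \textbf{57} (2004), 481--527.

\bibitem[CSV16]{CSV16} A. Constantin, W. Strauss and E. Varvaruca, \emph{Global bifurcation of steady gravity water waves with critical layers}, Acta Math. \textbf{217} (2016), 195--262.

\bibitem[DDMW24]{DDMW24} J. D\'avila, M. del Pino, M. Musso and M. H. Wheeler, \emph{Overhanging solitary water waves}, arXiv:2409.01182.

\bibitem[DPY26]{DPY26} L. Du, Y. Pu and C. Yang, \emph{Nonexistence of cusp singularities for gravity waves of extreme form}, arXiv:2611.11776.

\bibitem[DY26]{DY26} L. Du and C. Yang, \emph{Full-density degenerate stagnation points for water waves with general vorticity}, arXiv:2608.04280.

\bibitem[Dur83]{Dur83} P. L. Duren, \emph{Univalent functions}, Springer, 1983.

\bibitem[DH19]{DH19} S. A. Dyachenko and V. M. Hur, \emph{Stokes waves with constant vorticity: folds, gaps and fluid bubbles}, J. Fluid Mech. \textbf{878} (2019), 502--521.

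\bibitem[GWYZ25]{GWYZ25} C. Gui, J. Wang, W. Yang and Y. Zhang, \emph{Bifurcation analysis of Stokes waves with piecewise smooth vorticity in deep water}, arXiv:2511.03973.

\bibitem[GXX24]{GXX24} C. Gui, C. Xie and H. Xu, \emph{On a classification of steady solutions to two-dimensional Euler equations}, arXiv:2405.15327.

\bibitem[HN19]{HN19} F. Hamel and N. Nadirashvili, \emph{A Liouville theorem for the Euler equations in the plane}, Arch. Ration. Mech. Anal. \textbf{233} (2019), 599--642.

\bibitem[Hur06]{Hur06} V. M. Hur, \emph{Global bifurcation theory of deep-water waves with vorticity}, SIAM J. Math. Anal. \textbf{37} (2006), 1482--1521.

\bibitem[Hur11]{Hur11} V. M. Hur, \emph{Stokes waves with vorticity}, J. Anal. Math. \textbf{113} (2011), 331--386; arXiv:0911.5542.

\bibitem[HW22]{HW22} V. M. Hur and M. H. Wheeler, \emph{Overhanging and touching waves in constant vorticity flows}, J. Differential Equations \textbf{338} (2022), 572--590.

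\bibitem[Kie12]{Kie12} H. Kielh\"ofer, \emph{Bifurcation theory}, 2nd ed., Springer, 2012.

\bibitem[KL23]{KL23} V. Kozlov and E. Lokharu, \emph{Global bifurcation and highest waves on water of finite depth}, Arch. Ration. Mech. Anal. \textbf{247} (2023), Paper No. 98.

\bibitem[McL97]{McL97} J. B. McLeod, \emph{The Stokes and Krasovskii conjectures for the wave of greatest height}, Stud. Appl. Math. \textbf{98} (1997), 311--333.

\bibitem[Plo02]{Plo02} P. I. Plotnikov, \emph{A proof of the Stokes conjecture in the theory of surface waves}, Stud. Appl. Math. \textbf{108} (2002), 217--244.

\bibitem[Rab71]{Rab71} P. H. Rabinowitz, \emph{Some global results for nonlinear eigenvalue problems}, J. Funct. Anal. \textbf{7} (1971), 487--513.

\bibitem[Spi70]{Spi70} E. R. Spielvogel, \emph{A variational principle for waves of infinite depth}, Arch. Ration. Mech. Anal. \textbf{39} (1970), 189--205.

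\bibitem[SZ98]{SZ98} P. Sternberg and K. Zumbrun, \emph{Connectivity of phase boundaries in strictly convex domains}, Arch. Ration. Mech. Anal. \textbf{141} (1998), 375--400.

\bibitem[Sto80]{Sto80} G. G. Stokes, \emph{Mathematical and physical papers}, vol. I, Cambridge, 1880.

\bibitem[SW16]{SW16} W. A. Strauss and M. H. Wheeler, \emph{Bound on the slope of steady water waves with favorable vorticity}, Arch. Ration. Mech. Anal. \textbf{222} (2016), 1555--1580.

\bibitem[Tol78]{Tol78} J. F. Toland, \emph{On the existence of a wave of greatest height and Stokes's conjecture}, Proc. Roy. Soc. London Ser. A \textbf{363} (1978), 469--485.

\bibitem[Var09]{Var09} E. Varvaruca, \emph{On the existence of extreme waves and the Stokes conjecture with vorticity}, J. Differential Equations \textbf{246} (2009), 4043--4076.

\bibitem[VW11]{VW11} E. Varvaruca and G. S. Weiss, \emph{A geometric approach to generalized Stokes conjectures}, Acta Math. \textbf{206} (2011), 363--403.

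\bibitem[VW12]{VW12} E. Varvaruca and G. S. Weiss, \emph{The Stokes conjecture for waves with vorticity}, Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire \textbf{29} (2012), 861--885.

\bibitem[WW24]{WW24} E. Wahl\'en and J. Weber, \emph{Large-amplitude steady gravity water waves with general vorticity and critical layers}, Duke Math. J. \textbf{173} (2024), 2197--2258.

\end{thebibliography}

\end{document}
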